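# Classification of dualities of fusion spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify bounded-spread isomorphisms between (multi)fusion spin chains up to finite-depth circuits, without ancillas or translation invariance. A complete invariant is an invertible bimodule category together with an invertible element of its localized Grothendieck group, and we determine its range. This answers three questions of Jones, Schatz and Williamson. The invariant extends to isomorphisms with decaying tails, which gives a converse to the Lieb–Robinson bound on every fusion spin chain.

## 1. Introduction

### 1.1 The problem

Let $\mathcal C$ be an indecomposable unitary multifusion category, taken strict, with tensor product written by juxtaposition. Call an object *full* if it contains every simple object. Fix $X\in\mathcal C$ with $X^m$ full for some $m\ge1$; all higher powers are then full.

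The *fusion spin chain* $A=A(\mathcal C,X)$ is the C\*-inductive limit of the algebras $A_I=\operatorname{End}(X^{|I|})$ over finite intervals $I\subset\mathbb Z$. Examples include qudit chains, their subalgebras invariant under a fusion category symmetry, and boundary algebras of Levin–Wen models. Throughout, $B=A(\mathcal D,Y)$ is a second chain.

Let $I^{+r}$ be the $r$-neighbourhood of $I$. An isomorphism $\alpha:A\to B$ is *almost local with tails $f$* if $f$ decreases to $0$,
$$\operatorname{dist}(\alpha(a),B_{I^{+r}})\le f(r)\|a\|\qquad(a\in A_I),$$
and the same holds for $\alpha^{-1}$. It is a *duality* (a bounded-spread isomorphism) if $f$ is eventually zero. Dualities $A\to A$ are called quantum cellular automata (QCA).

A *layer* is an automorphism $\prod_I\operatorname{Ad}g_I$, where the $I$ partition $\mathbb Z$ into intervals of bounded length and the gates $g_I\in A_I$ are unitary. A *circuit* is a finite product of layers. Write $\mathcal Q(A)$ for the group of QCA modulo circuits.

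The best previous results are the following.

* Gross, Nesme, Vogts and Werner [GNVW] computed $\mathcal Q(A)$ for $\mathcal C=\mathrm{Hilb}$. Ranard, Walter and Witteveen [RWW] extended this to almost local automorphisms. Group-equivariant QCA of qudit chains were studied in [GSSC].
* Jones [J] constructed a homomorphism $\mathrm{DHR}:\mathcal Q(A)\to\operatorname{Aut}_{br}(Z(\mathcal C))\cong\operatorname{BrPic}(\mathcal C)$.
* Jones and Lim [JL] defined a numerical index $\operatorname{Ind}$ and proved it complete for the Fibonacci chain.
* For the regular representation of a finite group $G$, the pair $(\operatorname{Ind},\mathrm{DHR})$ is complete. This is due to Ma, Li and Cheng [MLC] for abelian $G$, and to Jones, Schatz and Williamson [JSW] in general.
* Bunner and Jones [BJ] showed that, after adding infinite-dimensional ancillas, the chains themselves are classified by $Z(\mathcal C)$.

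The introduction of [JSW] leaves open the full classification of dualities, the classification of QCA on edge-restricted chains, and the image of $\operatorname{Ind}\times\mathrm{DHR}$ for regular representations. The classification problem is raised again in [JY]. We solve all three problems.

### 1.2 The invariant

A *Morita context* is an indecomposable unitary multifusion category in block form
$$\mathcal E=\begin{pmatrix}\mathcal C&\mathcal M\\ \mathcal M^\vee&\mathcal D\end{pmatrix}.$$
We use two standard facts of Morita theory [ENO, KZ], with all categories and functors unitary.

* **(M1)** The categories $\mathcal M$ that occur are exactly the invertible $\mathcal C$–$\mathcal D$ bimodule categories. The context is recovered as the $\mathcal C$-module endofunctors of $\mathcal C\oplus\mathcal M$. So a bimodule equivalence extends to an equivalence of contexts fixing $\mathcal C$ and $\mathcal D$.
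* **(M2)** In an indecomposable multifusion category with three diagonal blocks, the tensor product gives $\mathcal E_{12}\boxtimes_{\mathcal E_{22}}\mathcal E_{23}\simeq\mathcal E_{13}$.

Put $K(\cdot)=K_0(\cdot)\otimes\mathbb Q$, $x=[X]$ and $y=[Y]$. Let $e_X\in\mathbb Q[x]$ be the idempotent for which $\hat x=e_Xx$ is invertible in $e_X\mathbb Q[x]$ and $(1-e_X)x$ is nilpotent. Then $\hat x^k$ is defined for all $k\in\mathbb Z$, with $\hat x^0=e_X$. If $\nu$ bounds the numbers of simple objects of $\mathcal C$ and $\mathcal D$, then $\hat x^k=x^k$ and $\hat y^k=y^k$ for $k\ge\nu$.

**Definition.** A *shift class* from $A$ to $B$ is a pair $(\mathcal M,u)$, where $\mathcal M$ is an invertible $\mathcal C$–$\mathcal D$ bimodule category and $u\in e_XK(\mathcal M)e_Y$. We require that, for some $u'\in e_YK(\mathcal M^\vee)e_X$ and some $n\geq1$,
$$uu'=e_X,\qquad u'u=e_Y,\qquad x^nu=uy^n,$$
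and that $x^nu$ and $y^nu'$ are classes of objects. Two pairs are identified if a bimodule equivalence carries one to the other.

The product is $(\mathcal M_1,u_1)(\mathcal M_2,u_2)=(\mathcal M_1\boxtimes_{\mathcal D}\mathcal M_2,u_1u_2)$, and the *trivial class* is $(\mathcal C,e_X)$.

### 1.3 Results

**Theorem A.** Each almost local isomorphism $\alpha:A\to B$ has a shift class $\sigma(\alpha)$, with $\sigma(\beta\circ\alpha)=\sigma(\alpha)\sigma(\beta)$, and the following hold.

1. Every shift class is the class of a duality.
2. Two dualities $\alpha,\alpha'$ have the same class if and only if $\alpha^{-1}\alpha'$ is a circuit. Two layers then suffice.
3. A duality $A\to B$ exists if and only if an almost local isomorphism exists, if and only if some Morita context contains $P\in\mathcal M$ and $Q\in\mathcal M^\vee$ with
$$PQ\cong X^n,\qquad QP\cong Y^n\qquad\text{for some }n\ge1.$$
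Up to a circuit, every duality is the regrouping $\cdots(PQ)(PQ)\cdots=\cdots P(QP)Q\cdots$ for such a pair.

To describe $\mathcal Q(A)$, with its product read left to right, consider the ring
$$\Lambda=\{u\in e_XK(\mathcal C)e_X:\ x^nu=ux^n\in K_0(\mathcal C)\text{ for some }n\ge1\}.$$
Let $\omega$ be the Perron–Frobenius functional of Section 2. For fusion $\mathcal C$ it is the dimension $d$. Let $\Lambda_+^\times$ consist of the units $u$ with $\omega(u)>0$.

**Theorem B.** There is an exact sequence
$$\operatorname{Inv}(Z(\mathcal C))\xrightarrow{\,z\mapsto e_X[z]\,}\Lambda^\times_+\longrightarrow\mathcal Q(A)\longrightarrow\operatorname{BrPic}(\mathcal C),$$
where $\operatorname{Inv}$ is the group of invertible objects. The image of the last map consists of the $\mathcal M$ that admit $P,Q$ as in Theorem A(3), with $Y=X$.

Section 7 deduces the answers for edge-restricted chains and regular representations. It also shows that the kernel of $\operatorname{Ind}\times\mathrm{DHR}$ can contain a nonabelian free group.

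Call decay *rapid* if it is faster than every power. A *rapidly decaying interaction* is a family of self-adjoint $h_I(t)\in A_I$, continuous in $t\in[0,1]$, with $\sup_{t,I}|I|^p\|h_I(t)\|<\infty$ for all $p$.

**Theorem C.**

1. Let $\alpha:A\to B$ have tails $f$. For all large $r$ there are a duality $\beta$ with $\sigma(\beta)=\sigma(\alpha)$ and layers $\gamma_j,\gamma_j'$ such that, pointwise in norm,
$$\alpha=\lim_{j\to\infty}\gamma'_j\cdots\gamma_1'\,\beta\,\gamma_1\cdots\gamma_j .$$
The gates of $\gamma_j,\gamma'_j$ act on $2\cdot3^jr$ sites and lie within $Cf(3^{j-1}r)$ of $1$, where $C$ is an absolute constant.
2. An automorphism of $A$ is the time-one evolution of a rapidly decaying interaction if and only if it has rapidly decaying tails and trivial class.

### 1.4 Method

Our method has parallels with two ideas in Ghosh's paper [G]. First, the endomorphism algebras of alternating words in a 2-category with two 0-cells form a single structure containing both a planar algebra and its dual. Second, at finite depth everything factors through a bounded number of strands, which forces finiteness.

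Here the letters of the alternating word may vary, and the construction runs backwards. A duality produces a 2-category in which $A$ and $B$ are the two shadings of one infinite word. Bounded-width factorization makes this 2-category finite, and finiteness makes the word periodic.

Regrouping constructions of dualities appear in [JL, EJ]. Half-line algebras are used in [JL, HJJY], and near inclusions in [RWW]. The relation in Theorem A(3) is a categorical form of Williams's shift equivalence [Wi].

## 2. The half-line category

Write $S\prec T$ if $S$ is a summand of a finite multiple of $T$. Choose $m$ with $X^m$ and $Y^m$ full.

By indecomposability, $X^mcX^m$ is full for every simple $c$. So $v\mapsto xvx$ is a primitive matrix on $K_0(\mathcal C)$. Let $\omega$ be its positive eigenfunctional with $\omega(1)=1$. By uniqueness, $\omega(xv)=\omega(vx)=\lambda\omega(v)$, where $\lambda=\omega(x)$.

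Let $\operatorname{Tr}$ be the trace on endomorphism algebras that gives a minimal projection of type $c$ the weight $\omega(c)$. The traces $\lambda^{-|I|}\operatorname{Tr}$ define the unique tracial state of $A$. Let $A''$ be the weak closure in its GNS representation, and let $N_k\subset A''$ be the weak closure of $A_{(-\infty,k]}$. Define $M_k\subset B''$ in the same way.

Form a category whose objects are pairs $(k,c)$ with $k\in\mathbb Z$ and $c\in\mathcal C$, identifying $(k,Xc)$ with $(k+1,c)$. Think of $(k,c)$ as the word $\cdots XXc$ with its last $X$ at site $k$. Its morphisms are
$$\operatorname{Hom}((k,c),(l,c'))=\varinjlim_n\ \mathcal C(X^{n+k}c,X^{n+l}c'),$$
with connecting maps $g\mapsto1_X\otimes g$. Adjoining finite direct sums and ranges of projections gives a category $\mathcal H_A^0$. Completing weakly in the traces $\lambda^{-n}\operatorname{Tr}$, and adjoining ranges of projections again, gives $\mathcal H_A$.

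Right tensor multiplication makes both categories right $\mathcal C$-module categories. It extends normally to the completion because $\operatorname{Tr}(g\otimes1_c)\le C_c\operatorname{Tr}(g)$ for $g\geq0$.

Put $\xi_k=(k,1)$. Then $\operatorname{End}(\xi_k)=N_k$ and $\xi_kX=\xi_{k+1}$, and the functor $X$ induces the inclusion $N_k\subset N_{k+1}$. The corresponding objects of $\mathcal H_B$ are denoted $\eta_k$. **Functors act on the right**, so $PQ$ means first $P$, then $Q$.

Since large powers of $X$ are full, every object of $\mathcal H_A$ is $\prec\xi_k$. Hence $\operatorname{Hom}(\xi_k,-)$ identifies $\mathcal H_A$ with the finitely generated projective right Hilbert $N_k$-modules. In particular:

* A unital \*-homomorphism $\iota:N_k\to M_l$ extends to a linear \*-functor $P:\mathcal H_A\to\mathcal H_B$ with $\xi_kP=\eta_l$, namely extension of scalars.
* Taking the component at $\xi_k$ identifies natural transformations between \*-functors with intertwiners of the associated homomorphisms of $N_k$.

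The next lemma is a form of a standard subfactor fact (Ocneanu compactness; see also [We]). We include a proof that covers the multifusion case.

**Lemma 1.** Let $S$ be an object of a finite unitary left $\mathcal C$-module category, and let $L$ be the weak completion of $\bigcup_n\operatorname{End}(X^nS)$ in a faithful trace. The commutant of $\bigcup_n\operatorname{End}(X^n)$ in $L$ is $\operatorname{End}(S)$. In particular, $\mathcal C$ acts fully faithfully on $\mathcal H_A$.

*Proof.* Let $z$ be in the commutant, and let $z_n$ be its conditional expectation onto $\operatorname{End}(X^nS)$. Then $\|z-z_n\|_2\to0$, and $z_n$ commutes with $\operatorname{End}(X^n)$.

Decompose $X^n=\bigoplus_cH_{c,n}\otimes c$ over the simple objects. Then $z_n=\bigoplus_c1\otimes z_n(c)$ with $z_n(c)\in\operatorname{End}(cS)$. Let $1_j$ be the simple summands of the unit, and put $w_n=\bigoplus_jz_n(1_j)\in\operatorname{End}(S)$. Let $p_n\in\operatorname{End}(X^n)$ project onto the isotypic components of all the $1_j$. Then
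$$p_n(z-w_n)=p_n(z-z_n).$$

Let $s_n$ be the length of $X^n$, and choose $\ell$ with $s_{n+1}\le\ell s_n$ for all $n$. Since each $X^mcX^m$ is full, $\dim H_{1_j,n}\ge s_{n-2m}$ for $n\geq 2m$. Every simple object occurs in some $X^m1_j$. So in every block of $\operatorname{End}(X^{n+m})$, the projection $p_n$ has rank at least $s_{n-2m}$, while the block has size at most $s_{n+m}$.

The average of $p_n$ over the unitary group of $\operatorname{End}(X^{n+m})$ is therefore at least $\ell^{-3m}$. Since $z-w_n$ commutes with that group,
$$\ell^{-3m}\|z-w_n\|_2^2\le\|p_n(z-w_n)\|_2^2\le\|z-z_n\|_2^2\to0 .$$
Thus $z\in\operatorname{End}(S)$. The last assertion follows by taking $S=c\oplus c'$ in $\mathcal C$. ∎

## 3. The 2-category of an isomorphism

Let $\alpha:A\to B$ have tails $f$. It preserves the unique traces, so it extends to an isomorphism $A''\to B''$.

A *$\delta$-truncation* of $\alpha$ at $(k,l)$ is a homomorphism
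$$\iota=\operatorname{Ad}w\circ\alpha|_{N_k}:N_k\to M_l,$$
where $w\in B''$ is unitary and $\|w-1\|\le\delta$.

We use Christensen's near inclusion theorem ([C]; a self-contained proof is in [RWW]).

> There are absolute constants $\varepsilon_0,C_0>0$ with the following property. Let $N,M$ be hyperfinite von Neumann algebras on one Hilbert space. If each element of the unit ball of $N$ is within $\varepsilon\le\varepsilon_0$ of $M$, then $wNw^*\subset M$ for a unitary $w\in(N\cup M)''$ with $\|w-1\|\le C_0\varepsilon$.

Let $E$ be the trace-preserving expectation onto $M_{k+r}$. For local $a\in N_k$ we have $\|(1-E)\alpha(a)\|\le2f(r)\|a\|$. By Kaplansky density this holds on all of $N_k$.

Put $\delta(r)=2C_0f(r)$, and choose $r_\alpha\geq 1$ with $2f(r_\alpha)\le\varepsilon_0$ and $\delta(r_\alpha)\le1/10$. Then $\alpha$ and $\alpha^{-1}$ have $\delta(r)$-truncations at every $(k,k+r)$ with $r\ge r_\alpha$. For a duality, $\delta(r)=0$ for large $r$, and one simply restricts $\alpha$.

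**Lemma 2.** If $\iota,\iota'$ are $\delta$-truncations of $\alpha$ at $(k,l)$ and $\delta<1/2$, then $\iota'=\operatorname{Ad}v\circ\iota$ for a unitary $v\in M_l$ with $\|v-1\|\le4\delta$.

*Proof.* Let $w,w'$ be the implementing unitaries, and let $b$ be the expectation of $w'w^*$ onto $M_l$. Then $b\,\iota(a)=\iota'(a)\,b$ and $\|b-1\|\le2\delta<1$. The unitary $v=b|b|^{-1}$ also intertwines, and $\|v-b\|=\|1-|b|\|\le2\delta$. ∎

So whenever a truncation with $\delta<1/2$ exists at $(k,l)$, it defines a functor $P_{k,l}=P^\alpha_{k,l}:\mathcal H_A\to\mathcal H_B$, unique up to unitary isomorphism. Directly from the definition,
$$P_{k-1,l}\cong XP_{k,l},\qquad P_{k,l+1}\cong P_{k,l}Y,\qquad P^{\mathrm{id}}_{k,l}\cong X^{l-k}\quad(l\ge k).\tag{1}$$
A composite of truncations is a truncation of the composite, and the errors add. Hence
$$P^\alpha_{k,l}P^\beta_{l,p}\cong P^{\beta\circ\alpha}_{k,p}\qquad(l-k\ge r_\alpha,\ p-l\ge r_\beta).\tag{2}$$

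Let $\mathcal M_\alpha$ be the category of \*-functors $S$ with $S\prec P_{k,l}$ for some $(k,l)$.

**Lemma 3 (bounded width).** If $l-k\ge r_\alpha+2m$, then $S\prec P_{k,l}$ for every $S\in\mathcal M_\alpha$.

*Proof.* Large powers of $X$ and $Y$ contain the unit, so (1) gives $S\prec P_{-p,p}$ for large $p$. For suitable $i,j\ge0$, fullness gives
$$P_{-p,p}\cong X^iP_{k+m,l-m}Y^j\prec X^mP_{k+m,l-m}Y^m\cong P_{k,l}.\qquad∎$$

By Lemma 1 we may identify $\mathcal M_{\mathrm{id}_A}$ with $\mathcal C$. By Lemma 3 and (2), $\mathcal M_\alpha\mathcal M_\beta\subset\mathcal M_{\beta\circ\alpha}$.

**Proposition 4.** Under composition of functors,
$$\mathcal E_\alpha=\begin{pmatrix}\mathcal C&\mathcal M_\alpha\\ \mathcal M_{\alpha^{-1}}&\mathcal D\end{pmatrix}$$
is a Morita context.

*Proof.* Take $P=P^\alpha_{k,l}$ and $Q=P^{\alpha^{-1}}_{l,p}$, with both gaps at least $r_\alpha+2m$. Then $PQ\cong X^n$, where $n=p-k$. Truncations are injective, so $Q$ is faithful and $\operatorname{End}(P)$ embeds in the finite-dimensional algebra $\operatorname{End}(X^n)$. By Lemma 3, $\mathcal M_\alpha$ is semisimple with finitely many simple objects. The same holds for $\mathcal M_{\alpha^{-1}}$.

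It remains to construct duals. By Lemma 2, after a unitary conjugation the two truncations compose to the inclusion $N_k\subset N_p$. They therefore identify $M_l$ with an intermediate von Neumann algebra $N_k\subset M\subset N_p$, and $P$ with $-\otimes_{N_k}M$.

Choose a coevaluation $R:1\to X^n\overline{X^n}$. Every $1_jX^n$ is nonzero, so we may rescale $R$ to be an isometry. Then
$$F(a)=(1\otimes R^*)(a\otimes1)(1\otimes R)$$
is a conditional expectation $N_p\to N_k$. By Frobenius reciprocity, $a\mapsto(a\otimes1)(1\otimes R)$ identifies $N_p$, with inner product $F(a^*b)$, with $\operatorname{Hom}(\xi_k,\xi_p\overline{X^n})$. This is a finitely generated projective Hilbert $N_k$-module.

The trace-preserving expectation $N_p\to M$ is right $N_k$-linear. So $M$ is a direct summand of this module, and is itself a finitely generated projective Hilbert $N_k$-module. Restriction of scalars from $M$ to $N_k$, with inner products composed with $F$, is therefore a \*-functor $\bar P:\mathcal H_B\to\mathcal H_A$.

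The functor $\bar P$ is right adjoint to $P$. The unit and counit, together with their \*-adjoints, make it a two-sided dual. The unit is isometric because $F(1)=1$, so $1\prec P\bar P$. In the same way $Q$ has a dual with $1\prec Q\bar Q$. By uniqueness of duals,
$$\bar P\prec Q\bar Q\bar P\cong Q\,\overline{PQ}\cong Q\,\overline{X^n}\in\mathcal M_{\alpha^{-1}} .$$
By Lemma 3, every object of $\mathcal M_\alpha$ has a dual in $\mathcal M_{\alpha^{-1}}$, and symmetrically. Finally, $\mathcal E_\alpha$ is indecomposable because $\mathcal C$ and $\mathcal D$ are and $\mathcal M_\alpha\neq0$. ∎

Define
$$u_\alpha=\hat x^{k}\,[P_{k,l}]\,\hat y^{-l},\qquad\sigma(\alpha)=(\mathcal M_\alpha,u_\alpha).$$
By (1), $u_\alpha$ does not depend on $(k,l)$. If $l-k\ge t:=r_\alpha+2\nu$, then $P_{k,l}\cong X^\nu P_{k+\nu,l-\nu}Y^\nu$. Its class is then fixed by $e_X$ and $e_Y$, so
$$[P_{k,l}]=\hat x^{-k}u_\alpha\hat y^{l}\qquad(l-k\ge t).\tag{3}$$

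**Proposition 5.** The pair $\sigma(\alpha)$ is a shift class, and $\sigma(\beta\circ\alpha)=\sigma(\alpha)\sigma(\beta)$.

*Proof.* The categories attached to $\alpha$, $\beta$, $\beta\circ\alpha$, their inverses and the identities form an indecomposable multifusion category with three diagonal blocks. Multiplicativity follows from (M2), (2) and (3). In particular, $u'=u_{\alpha^{-1}}$ is inverse to $u_\alpha$.

For each $k$ there is a faithful functor $Q\in\mathcal M_{\alpha^{-1}}$ with $P_{k,k+t}Q\cong X^{2t}$. So the length of $P_{k,k+t}$ is at most that of $X^{2t}$. As $\mathcal M_\alpha$ has finitely many simple objects, two of the classes $[P_{k,k+t}]$ coincide. By (3), $x^nu_\alpha=u_\alpha y^n$ for some $n\ge1$.

Replace $n$ by a large multiple. Then $x^nu_\alpha=[P^\alpha_{-n,0}]$ and $y^nu'=[P^{\alpha^{-1}}_{-n,0}]$ are classes of objects. ∎

## 4. Ladders

A *ladder of step $r$* in a Morita context consists of objects $P_i$ and unitaries
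$$\phi_i:Z_i\to P_iP_{i+1}\qquad(i\in\mathbb Z).$$
For even $i$, $P_i\in\mathcal M$ and $Z_i=X^{2r}$. For odd $i$, $P_i\in\mathcal M^\vee$ and $Z_i=Y^{2r}$.

Let $W$ be the C\*-inductive limit of the algebras $\operatorname{End}(P_i\cdots P_{j-1})$. For $i<j$ of equal parity, put
$$\phi_{ij}=\phi_i\otimes\phi_{i+2}\otimes\cdots\otimes\phi_{j-2}.$$
Conjugation by $\phi_{ij}$ identifies $\operatorname{End}(P_i\cdots P_{j-1})$ with $A_{(ir,jr]}$ for even $i,j$, and with $B_{(ir,jr]}$ for odd $i,j$. This gives isomorphisms $\Phi_+:A\to W$ and $\Phi_-:B\to W$.

The isomorphism $\beta=\Phi_-^{-1}\Phi_+$ maps $A_{(ir,jr]}$ into $B_{((i-1)r,(j+1)r]}$ for even $i,j$, and its inverse behaves in the same way. We call $\beta$ the *duality of the ladder*. Two rules follow at once.

* **(L1)** Replacing the $P_i$ by unitarily isomorphic objects, and transporting the $\phi_i$, does not change $\beta$.
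* **(L2)** Replacing each $\phi_i$ by $\phi_ig_i$, with $g_i\in\operatorname{End}(Z_i)$ unitary, changes $\beta$ to $\gamma'\beta\gamma$. Here $\gamma=\prod_{i\text{ even}}\operatorname{Ad}g_i$ and $\gamma'=\prod_{i\text{ odd}}\operatorname{Ad}g_i^*$ are layers.

**Proposition 6.** The duality of a ladder has class $(\mathcal M,\ e_X[P_0]\hat y^{-r})$.

*Proof.* Define $\mathcal H^0$ like $\mathcal H_A^0$, but from pairs $(k,S)$ with $S\in\mathcal M$. It is a right $\mathcal D$-module category, and right multiplication gives a bimodule functor $\mathcal M\to\operatorname{Fun}(\mathcal H_A^0,\mathcal H^0)$.

For $c,c'\in\mathcal D$, consider
$$\varinjlim_{i\to-\infty}\ \mathcal E(P_i\cdots P_0\,c,\ P_i\cdots P_0\,c').$$
The odd $\phi_i$ identify this space with $\mathcal H_B^0(\eta_rc,\eta_rc')$. The even $\phi_i$ identify it with $\mathcal H^0(\xi_0P_0c,\xi_0P_0c')$.

Since $P_0P_1\cong X^{2r}$ and $P_{-1}P_0\cong Y^{2r}$, we have $1\prec P_0\bar P_0$ and $1\prec\bar P_0P_0$. So the objects just considered generate both categories under sums and summands. We obtain an equivalence $\mathcal H^0\simeq\mathcal H_B^0$ of $\mathcal D$-module categories.

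Under this equivalence, the functor of $P_0$ sends $\xi_0$ to $\eta_r$ and acts on endomorphisms by $\beta$. Since $\beta$ preserves the trace, this functor extends normally to the completions, where it is $P^\beta_{0,r}$. The functor of any $S\in\mathcal M$ extends too, because $S\prec(S\bar P_0)P_0$.

We thus have a bimodule functor $\mathcal M\to\mathcal M_\beta$ sending $P_0$ to $P^\beta_{0,r}$. It is fully faithful by Lemma 1. It is then essentially surjective by (1) and Lemma 3. ∎

**Proposition 7.** Let $\alpha$ be almost local. For each $r\ge r_\alpha$ there is a ladder of step $r$ in $\mathcal E_\alpha$, with $P_i=P^{\alpha^{\pm1}}_{ir,(i+1)r}$, whose duality $\beta_r$ satisfies:

1. $\sigma(\beta_r)=\sigma(\alpha)$;
2. $\beta_r\to\alpha$ pointwise as $r\to\infty$;
3. $\beta_r=\alpha$ if $f(r)=0$.

*Proof.* Identify $A''$ with $B''$ through $\alpha$. Put $\zeta_i=\xi_{ir}$ for even $i$ and $\zeta_i=\eta_{ir}$ for odd $i$. Let $L_i=\operatorname{End}(\zeta_i)$ and $\delta=\delta(r)$.

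Choose $\delta$-truncations $\iota_i:L_i\to L_{i+1}$, of $\alpha$ for even $i$ and of $\alpha^{-1}$ for odd $i$. Let $P_i$ be their functors. Both $\iota_{i+1}\iota_i$ and the inclusion $L_i\subset L_{i+2}$ are $2\delta$-truncations of the identity. Lemma 2 gives unitaries $v_i\in L_{i+2}$ with
$$\iota_{i+1}\iota_i(a)=v_iav_i^*,\qquad\|v_i-1\|\le8\delta .$$
Thus $v_i$ is the component at $\zeta_i$ of a unitary $\phi_i:Z_i\to P_iP_{i+1}$. This defines the ladder, and assertion 1 is Proposition 6.

The component of $\phi_{ij}$ at $\zeta_i$ is $V_{i,j}=v_{j-2}\cdots v_{i+2}v_i$. Let $i<j$ be even and $a\in A_{(ir,jr]}$. By definition,
$$\Phi_-(\beta_r(a))=1_{P_{i-1}}\otimes\Phi_+(a)\otimes1_{P_j}.$$
Taking components at $\zeta_{i-1}$ gives
$$\beta_r(a)=V_{i-1,j+1}^*\ \iota_j\big(V_{i,j}\,a\,V_{i,j}^*\big)\ V_{i-1,j+1}.$$

If $\delta=0$, the right side is $a$, which proves assertion 3. In general, take $i=-2$ and $j=2$. The right side then conjugates $a$ by six unitaries, each within $8\delta$ of $1$. So $\|\beta_r(a)-\alpha(a)\|\le96\,\delta(r)\|a\|$ on $A_{(-2r,2r]}$, which proves assertion 2. ∎

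## 5. Proofs of Theorems A and B

**Lemma 8.** Let $\gamma\in\operatorname{Aut}(A)$ be a pointwise limit of automorphisms $\operatorname{Ad}U_n$, with $U_n$ local unitaries in $A_{(-\infty,k]}$. Suppose $\gamma|_{N_k}$ is a $\delta$-truncation at $(k,k)$ of an almost local automorphism $\alpha$, with $\delta<1/2$. Then $\sigma(\alpha)$ is trivial.

*Proof.* For $g:\xi_kc\to\xi_kc'$ in $\mathcal H_A^0$, put
$$\Gamma(g)=\lim_n\,(U_n\otimes1_{c'})\,g\,(U_n\otimes1_c)^* .$$
The limit exists in norm when $c=c'=X^m$, by hypothesis. It exists in general because $c,c'\prec X^m$ and these conjugations fix the morphisms coming from $\mathcal C$.

The map $\Gamma$ preserves traces and commutes with the right action of $\mathcal C$. So it extends to a $\mathcal C$-module endofunctor of $\mathcal H_A$. The same construction with $U_n^*$ gives its inverse.

Now $\Gamma\cong P^\alpha_{k,k}$, so $c\mapsto\Gamma c$ is a bimodule functor $\mathcal C\to\mathcal M_\alpha$. It is fully faithful by Lemma 1 and the invertibility of $\Gamma$. It is essentially surjective by (1) and Lemma 3. It identifies $u_\alpha$ with $\hat x^k\hat x^{-k}=e_X$. ∎

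**Proof of Theorem A.** Proposition 5 provides the multiplicative invariant.

(1) Given a shift class, take $u'$ and $n$ as in the definition, and replace $n$ by a multiple that is at least $\nu$. Choose objects with $[P]=x^nu$ and $[Q]=y^nu'$. The defining relations give $[PQ]=x^{2n}$ and $[QP]=y^{2n}$. So there are unitaries $X^{2n}\to PQ$ and $Y^{2n}\to QP$. They define a ladder of step $n$ with $P_{2i}=P$ and $P_{2i+1}=Q$. By Proposition 6, its duality has class $(\mathcal M,x^nu\hat y^{-n})=(\mathcal M,u)$.

(2) A layer has trivial class by Lemma 8: take $k$ to be the right endpoint of one of its intervals, and $\gamma$ to be the part of the layer up to $k$. Hence all circuits have trivial class.

For the converse, by multiplicativity it suffices to treat a QCA $\alpha$ of trivial class. For large $r$, it is the duality of the ladder in Proposition 7. Use (M1) to move this ladder to the context whose four blocks are all $\mathcal C$, sending $u_\alpha$ to $e_X$. The inverse element $u_{\alpha^{-1}}$ then also goes to $e_X$.

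By (3), $[P_i]=x^r$ for every $i$. By (L1) we may assume $P_i=X^r$. The ladder with these objects and all $\phi_i=1$ gives the identity automorphism. By (L2), $\alpha$ is a product of two layers.

(3) An almost local isomorphism has a shift class, and the proof of (1) produces $P$ and $Q$ from it. Conversely, given $P,Q,n$, the objects $P_{2i}=P$ and $P_{2i+1}=QPQ$ form a ladder of step $n$, and so give a duality. The last assertion follows from (2) and the proof of (1). ∎

**Proof of Theorem B.** By Theorem A, $\mathcal Q(A)$ is the group of shift classes from $A$ to $A$. Map it to $\operatorname{BrPic}(\mathcal C)$ by forgetting $u$. The description of the image follows from the preceding proof and Proposition 6.

The kernel consists of the classes $(\mathcal C,u)$. For such a class, $u$ is a unit of $\Lambda$. Also $\omega(u)>0$, because $x^nu$ is the class of a nonzero object.

Conversely, the Perron–Frobenius theorem gives a vector $\rho$ with strictly positive coordinates such that $\lambda^{-2k}x^kvx^k\to\omega(v)\rho$ for all $v$. If $u\in\Lambda$ commutes with $x^n$, then along multiples $k$ of $n$,
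$$\lambda^{-2k}x^{2k}u\longrightarrow\rho u=\omega(u)\rho .$$
So $\omega$ is multiplicative on $\Lambda$. Moreover, if $\omega(u)>0$, then $x^{2k}u$ is the class of an object for large such $k$. Applying this to $u$ and $u^{-1}$ shows that each $u\in\Lambda_+^\times$ defines a shift class.

Finally, the bimodule autoequivalences of $\mathcal C$ are the multiplications by invertible objects of $Z(\mathcal C)$. This gives exactness at $\Lambda_+^\times$. ∎

## 6. Proof of Theorem C

(1) Let $(P_i,\phi_i)$ be the ladder of step $r$ from Proposition 7, and put $\delta=\delta(r)$. The formulas
$$P_i'=P_{3i}P_{3i+1}P_{3i+2},\qquad\phi'_i=\phi_{3i}\otimes\phi_{3i+2}\otimes\phi_{3i+4}$$
define a ladder of step $3r$ with the same duality $\beta_r$. Let $(P_i'',\phi''_i)$ be the ladder of step $3r$ from Proposition 7.

Both $P_i'$ and $P_i''$ come from $3\delta$-truncations. Lemma 2 gives unitaries $\theta_i:P_i'\to P_i''$ whose components at $\zeta_{3i}$ are within $12\delta$ of $1$. Put
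$$g_i=(\phi_i')^*(\theta_i\otimes\theta_{i+1})^*\phi_i''.$$
By Lemma 1, $g_i$ is a unitary in $\operatorname{End}(X^{6r})$ or $\operatorname{End}(Y^{6r})$. Its component is a product of six unitaries, each within $12\delta$ of $1$. So $\|g_i-1\|\le72\delta$.

By (L1) and (L2), $\beta_{3r}=\gamma_1'\beta_r\gamma_1$ for layers with gates $g_i^{\pm1}$. Repeat at steps $3r,9r,\dots$ and apply Proposition 7.

(2) We use the Lieb–Robinson bound [NSY]. For a rapidly decaying interaction and each $p\geq 2$, the finite-volume evolutions over subintervals of $[0,1]$ satisfy, uniformly,
$$\|[\alpha(a),b]\|\le C_p\|a\|\|b\|\sum_{i\in I,\,j\in J}(1+|i-j|)^{-p}\qquad(a\in A_I,\ b\in A_J).$$
Its proof uses only that algebras of disjoint intervals commute, so it applies to $A$. As in [NSY], Duhamel's formula then shows that the infinite-volume evolution exists, has rapidly decaying tails, and depends pointwise continuously on the interaction.

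Consider such an evolution. The terms $h_I(t)$ with $0,1\in I$ have total norm at most some $\kappa<\infty$. Over a time interval of length $\varepsilon$, the interaction picture writes the evolution as $\operatorname{Ad}w\circ\alpha^{\rm cut}$. Here $\alpha^{\rm cut}$ omits those terms, and $w\in A$ is a unitary with $\|w-1\|\le\kappa\varepsilon$.

On $N_0$, the automorphism $\alpha^{\rm cut}$ agrees with the evolution $\gamma$ of the terms supported in $(-\infty,0]$. So Lemma 8 applies when $\kappa\varepsilon<1/2$. Subdividing $[0,1]$ shows that the time-one evolution has trivial class.

Conversely, let $\alpha$ have rapid tails and trivial class. In part (1), $\beta$ is then a product of two layers, by Theorem A. The gates of $\gamma_j$ and $\gamma_j'$ have logarithms of norm $O(f(3^{j-1}r))$.

Run all the layers in order, using continuous bump functions in time. Give $\gamma_j$ and $\gamma'_j$ time slots of length proportional to $2^{-j}$, accumulating at the two ends of $[0,1]$. The terms on $2\cdot3^jr$ sites then have norm $O(2^jf(3^{j-1}r))$, so the interaction decays rapidly. By continuity in the interaction, its time-one evolution is the limit in part (1), which is $\alpha$. ∎

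## 7. Consequences

### 7.1 Edge-restricted chains

Let $T$ be a primitive $p\times p$ matrix of nonnegative integers. The edge-restricted chain $A_T$ of [JSW] consists of the operators on paths in the graph of $T$ that preserve both endpoints. It is the fusion spin chain of $\operatorname{Mat}_p(\mathrm{Hilb})$ with $x=T$.

These categories are Morita equivalent to $\mathrm{Hilb}$. So their centers are trivial, and the only context between two of them is $\operatorname{Mat}_{p+q}(\mathrm{Hilb})$. Theorems A and B give the following.

**Corollary 9.** A duality $A_T\to A_{T'}$ exists if and only if $T^n=RS$ and $(T')^n=SR$ for some $n\geq1$ and some nonnegative integer matrices $R,S$. Moreover, $\mathcal Q(A_T)\cong\Lambda_+^\times$, where
$$\Lambda=\{u\in e_T\operatorname{Mat}_p(\mathbb Q)e_T:\ T^nu=uT^n\in\operatorname{Mat}_p(\mathbb Z)\text{ for some }n\geq1\}.$$

### 7.2 The earlier invariants

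**Proposition 10.** Let $\mathcal C$ be fusion, and let $\alpha$ be a QCA of class $(\mathcal M,u)$. Then $\operatorname{Ind}(\alpha)=d(u)^{-1}$, and $\mathrm{DHR}(\alpha)$ is the braided equivalence associated with $\mathcal M$.

*Proof.* By Proposition 7, $\alpha$ is the duality of a ladder of some step $r$. By [JL],
$$\operatorname{Ind}(\alpha)^2=[N_r:N_0]\,/\,[N_r:\alpha(N_0)].$$
The inclusion $\alpha(N_0)\subset N_r$ is the completion of $\bigcup_n\operatorname{End}(X^n)\subset\bigcup_n\operatorname{End}(X^nP_0)$. This standard subfactor has index $d(P_0)^2$ [We, JL], and similarly $[N_r:N_0]=d(X)^{2r}$. The first claim follows from Proposition 6.

In [J], the DHR bimodule of $z\in Z(\mathcal C)$ is the completion of $\varinjlim\mathcal C(X^jX^k,X^jzX^k)$. The half-braiding defines its left action and identifies the different positions of $z$.

Given $z=z_+\oplus z_-\in Z(\mathcal E)$, insert $z$ in the same way into the words $P_i\cdots P_j$. This gives a $W$-bimodule. Placing $z$ at an even cut identifies it, through $\Phi_+$, with the bimodule of $z_+$. Placing $z$ at an odd cut identifies it, through $\Phi_-$, with the bimodule of $z_-$. These identifications respect morphisms and tensor products, because half-braidings do.

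So $\mathrm{DHR}(\alpha)$ is the equivalence $z_+\mapsto z_-$, which is the one associated with $\mathcal M$ [ENO]. ∎

### 7.3 Regular representations

Let $\mathcal C$ be an integral fusion category of dimension $D$, and let $X=\bigoplus_cd(c)\,c$. For $\mathcal C=\operatorname{Rep}(G)$, this is the regular representation and $D=|G|$.

For simple objects $S,S'$ of an invertible $\mathcal C$-bimodule category $\mathcal M$, the number $d(S)d(S')=d(S\bar S')$ is an integer. Hence $d(S)=k_S\sqrt{s}$ for integers $k_S$ and a single squarefree integer $s=s(\mathcal M)$.

**Corollary 11.** The map $\operatorname{Ind}\times\mathrm{DHR}$ is injective on $\mathcal Q(A)$, with image
$$\big\{(t,\mathcal M):\ \mathcal M\in\operatorname{BrPic}(\mathcal C),\ \ t\in\sqrt{s(\mathcal M)}\cdot\mathbb Z[1/D]^\times_+\big\}.$$

*Proof.* Put $\rho_{\mathcal M}=\sum_Sd(S)[S]$. Frobenius reciprocity gives $x[S]=[S]x=d(S)\rho_{\mathcal M}$. Taking dimensions gives $\sum_Sd(S)^2=D$. So $g^2s$ divides $D$, where $g=\gcd_S k_S$.

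We have $e_X=x/D$. The elements of $e_XK(\mathcal M)e_X$ are therefore $u=t\rho_{\mathcal M}/D$ with $t=d(u)\in\sqrt s\,\mathbb Q$. They all commute with $x$, and for $t\neq0$ the inverse is $t^{-1}\rho_{\mathcal M^\vee}/D$.

Thus $(\mathcal M,u)$ is a shift class exactly when $t>0$ and $t^{\pm1}g\sqrt s\in\mathbb Z[1/D]$. Since $g$ and $s$ are units of that ring, this says $t\in\sqrt s\,\mathbb Z[1/D]_+^\times$. That set is closed under inversion, so Proposition 10 finishes the proof. ∎

### 7.4 Three examples

**The kernel of $\operatorname{Ind}\times\mathrm{DHR}$ can be large.** Take $\mathcal C=\mathrm{Hilb}(S_3)$ and $x=1+\sum_{g\in S_3}g$. This element is central and invertible in $\mathbb Q[S_3]$, so $\mathbb Z[S_3]\subset\Lambda$. As $S_3$ has trivial center, every invertible central object has class $1$. Hence the units of augmentation one in $\mathbb Z[S_3]$ embed in the kernel of $\operatorname{Ind}\times\mathrm{DHR}$. They contain a nonabelian free group [HP].

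**Cyclotomic units.** Let $p\ge5$ be prime, $\mathcal C=PSU(2)_{p-2}$, and $X$ the spin-one object. The fusion ring has rank $(p-1)/2$ and is generated by $x$. The number $d(x)=1+2\cos(2\pi/p)$ is an algebraic unit of the same degree. So $\Lambda\cong\mathbb Z[2\cos(2\pi/p)]$.

The Brauer–Picard group is trivial [E], and $\mathcal C$ has no nontrivial invertible objects. Dirichlet's unit theorem gives
$$\mathcal Q(A)\cong\mathbb Z^{(p-3)/2}.$$
The case $p=5$ is the theorem of Jones and Lim.

**Existence of Kramers–Wannier duality.** Let $\mathcal C=\operatorname{Rep}(\mathbb Z_2)$ and $X=p\cdot1\oplus q\cdot\mathrm{sgn}$, with $p,q\geq1$. The nontrivial invertible bimodule category $\mathcal M$ has one simple object $S$.

If $p=q$, then $P=pS$ and $Q=\bar S$ realize $\mathcal M$ by a QCA. If $p\ne q$, then $e_X=1$, and a shift class $(\mathcal M,u)$ would give a linear isomorphism $K(\mathcal C)\to K(\mathcal M)$ between spaces of dimensions $2$ and $1$. So Kramers–Wannier duality exists on this chain exactly when the on-site symmetry generator is traceless, even if decaying tails are allowed.
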